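\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\Oh}{\widehat{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\size}{size}
\newcommand{\Tight}{\texttt{Tight}}
\newcommand{\Split}{\texttt{Split}}
\newcommand{\Lower}{\texttt{Lower}}
\newcommand{\Phase}{\texttt{Phase}}

\title{Finding $k$-Edge Strongly Connected Components\\ in Almost-Linear Time for Every $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $k$-edge strongly connected components of a directed graph with $m$ edges, that is, its maximal $k$-edge-connected subgraphs, can be found in expected time $m^{1+o(1)}$. The bound does not depend on $k$, and the edges may have polynomially bounded integer weights. Earlier algorithms take $O(\min\{n^2,m^{3/2}\})$ time for $k=2$, $O(k^{3/2}m^{3/2}\log n)$ time for general $k$, and about $mn$ time on weighted graphs. Our algorithm is Las Vegas. Within the same bound it maintains the components under edge deletions, or computes them for all values of $k$ at once. The analogous statement for vertex connectivity would give triangle detection in time $n^{2+o(1)}$.
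\end{abstract}

\section{Introduction}

\paragraph*{Problem Description.}
A directed graph is \emph{$k$-edge-connected} if at least $k$ edges leave every nonempty proper subset of its vertices. In a weighted graph we ask for total weight at least $k$. The maximal $k$-edge-connected subgraphs of a graph $G$ are its \emph{$k$-edge strongly connected components} (keSCCs). They can be found by splitting $G$ along a cut of value less than $k$ and continuing on both sides. Each split can create new small cuts, so this process may take a linear number of rounds.

\paragraph*{Our Results.}
Henzinger, Krinninger and Loitzenbauer~\cite{HKL} computed the keSCCs in time $O(n^2)$ for $k=2$ and $O(n^2\log n)$ for constant $k$. We give a bound that is optimal up to a subpolynomial factor for the whole range of $k$.

\begin{theorem}\label{th:main}
Let $G$ be a directed graph with $n$ vertices, $m\ge n$ edges, and positive integer weights bounded by $m^{O(1)}$. Let $k$ be any positive integer. A Las Vegas algorithm computes the keSCCs of $G$ in expected time $m^{1+O(1/\log\log m)}$. In the same expected total time it maintains them under any sequence of edge deletions, even if each deletion is chosen with knowledge of the current partition into keSCCs.
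\end{theorem}

The same time suffices to compute the keSCCs for all $k$ simultaneously (Corollary~\ref{cor:all}). We do not reach linear time. In particular, for constant $k$ and $m=\Theta(n^2)$ the deterministic algorithm of~\cite{HKL} remains faster by a subpolynomial factor. We also give no new algorithm for vertex connectivity. Appendix~\ref{sec:vertex} shows that the vertex version of Theorem~\ref{th:main} would require a breakthrough in triangle detection.

\paragraph*{Related Work.}
For constant $k$, the bounds of~\cite{HKL} improved on the $O(mn)$ bound of Nagamochi and Watanabe~\cite{NW}. Chechik et al.~\cite{CHILP} then used local cut detection to obtain $O(m^{3/2})$ for $k=2$ and $O(m^{3/2}\log n)$ for constant $k$. Their dependence on $k$ is exponential. Forster et al.~\cite{FNSYY} reduced it and obtained expected time $O(k^{3/2}m^{3/2}\log n)$.

Fleischmann, Li, Saranurak and Wang~\cite{FLSW} recently showed how to find one minimum cut of a weighted directed graph in time $m^{1+o(1)}$, by a reduction to maximum flow. Repeating their algorithm gives the keSCCs in time $m^{1+o(1)}n$. The near-linear flow algorithm announced in~\cite{NL} would change only the subpolynomial factor of that bound.

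For undirected graphs, Saranurak and Yuan~\cite{SY} obtained time $O(m+n^{1+o(1)})$ for unit weights and $k=\log^{o(1)}n$. Nalam and Saranurak~\cite{NS} obtained $\widetilde O(m\min\{m^{3/4},n^{4/5}\})$ for weighted graphs. A different problem arises if the paths between two vertices may leave their class. Those classes are called blocks in~\cite{HKL} and $k$-edge-connected components in~\cite{GKKPP}.

\paragraph*{Techniques.}
We first arrange that only \emph{minimum} cuts have to be detected. Edges are removed one unit of capacity at a time, and once a vertex is split off, its outgoing edges are frozen. No relevant cut then falls below the value at which we detect it. Penalties on the size of a set, at logarithmically many scales, prevent us from splitting off nearly the whole graph at once.

To detect minimum cuts we send flow from a group of sources and recurse on the region where the flow gets stuck. Such batching is used by Chuzhoy, Mosenzon and Trabelsi~\cite{CMT}, and in the static approximation algorithms of Quanrud~\cite{Qua} and Mosenzon~\cite{Mos}. Quanrud keeps the regions small by perturbing all cut values. We need exact values, so we instead select a few \emph{sinks} that the regions must avoid. Cuts that contain a sink are found at a higher level, where the sinks serve as sources. We prove that few sinks suffice for any value of $k$, and that they can be selected online. We also show that a minimum cut never straddles the boundary of a region. Overlapping regions can therefore be turned into nearly disjoint subproblems.

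The online selection uses weight doubling in the style of Clarkson~\cite{Cla} and Alon et al.~\cite{AAABN}. Our random root follows Roditty and Zwick~\cite{RZ}, and our random priorities follow Cohen~\cite{Coh}. The regions grow monotonically, as in expander pruning~\cite{SW}. We maintain them by a variant of the dual barrier method of van den Brand et al.~\cite{BCK}; related variants appear in~\cite{Li,LW,CLMW}. The min-ratio cut data structure of~\cite{BCK} is the only non-elementary result that we use.

\paragraph*{Outline.}
Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:tools} introduces the regions and the sinks, and Section~\ref{sec:tight} uses them to maintain minimum cuts. Section~\ref{sec:algo} gives the algorithm for keSCCs, and Section~\ref{sec:all} extends it to all $k$ at once. The proofs are in Appendix~\ref{sec:proofs}, except for those of two subroutines, which are in Appendices~\ref{sec:sinks} and~\ref{sec:closure}.

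\section{Preliminaries}\label{sec:prelim}

For a function $x$ on vertices we write $x(U)=\sum_{v\in U}x(v)$. We regard a function with nonnegative integer values as a set of \emph{tokens} placed on vertices. A set of vertices or tokens is \emph{growing} if it never loses an element. Logarithms written $\log$ have base two.

\paragraph*{Edge Connectivity.}
Let $\omega(S,T)$ be the total weight of the edges of $G$ from $S$ to $T$. A single vertex counts as $k$-edge-connected. Two $k$-edge-connected subgraphs with a common vertex have a $k$-edge-connected union, so the keSCCs partition the vertices. If $S$ and $T$ are disjoint and $\omega(S,T)<k$, then every $k$-edge-connected subgraph of $G[S\cup T]$ lies within $S$ or within $T$. We may assume $k=m^{O(1)}$, since otherwise all keSCCs are single vertices.

\paragraph*{Parameters.}
Throughout, $m$ refers to the input graph. We assume that it exceeds a constant that depends on the exponent in the weight bound. The notation $\Oh(\cdot)$ hides factors $m^{O(1/\log\log m)}$. Let $h=\lceil\frac12\log\log m\rceil$, let $L$ be the smallest power of two with $L^h\ge 10m$, and let
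\[
\beta=2^{h+2}L^2,\qquad \chi=(2\log^4m)^{2^h}.
\]
Then $L$ and $\beta$ are $\Oh(1)$, and
\begin{equation}\label{eq:param}
(\chi\log m)^{O(h)}=2^{O(\sqrt{\log m}\,(\log\log m)^2)}=L^{o(1)}.
\end{equation}

\paragraph*{Networks.}
A \emph{network} is a directed multigraph with nonnegative integer capacities $c(e)\le m^{O(1)}$. We write $d(U)$ for the capacity of the edges leaving $U$. This function is submodular:
\[
d(U\cup U')+d(U\cap U')\le d(U)+d(U').
\]
The \emph{volume} $\vol(v)$ is one plus the initial number of edges leaving $v$. All our networks have total volume at most $10m$.

A network evolves in \emph{steps}. Step $0$ is the initialization. Each later step decreases one capacity by one. The steps that affect one edge are consecutive, and together they form the \emph{lowering} of that edge. There are $m^{O(1)}$ steps, and our algorithms will skip most of them.

A \emph{domain with bound $B$} is a growing vertex set $D$ with $\vol(D)\le B\le 10m$. Cut values of subsets of $D$ always refer to the whole network. For an integer $\lambda\ge1$, the domain is \emph{$\lambda$-connected} if $d(U)\ge\lambda$ at all times for every nonempty $U\subseteq D$. A set with $d(U)=\lambda$ is then called \emph{tight}. A tight set stays tight.

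We use the max-flow min-cut theorem in the following form.

\begin{observation}\label{obs:route}
Let $s,t\ge0$ be functions on $D$ and let $\gamma\ge0$. Then $s(U)\le\gamma d(U)+t(U)$ holds for all $U\subseteq D$ if and only if there is a weighted family of paths, possibly of length zero, with these properties. Weight $s(v)$ starts at each $v\in D$. Each edge $e$ carries at most $\gamma c(e)$. Weight at most $t(v)$ ends at each $v\in D$, and the rest ends outside $D$.
\end{observation}

\section{Closed sets and sinks in subgraphs}\label{sec:tools}

Our aim is to divide a domain into smaller ones without cutting through a tight set. The regions that we use are the following.

\begin{definition}
Let $F$ be a function on the subsets of $D$. A set $P\subseteq D$ is \emph{closed for $F$ in $D$} if $F(P)\le0$, and $F(U)>F(P)$ whenever $P\subsetneq U\subseteq D$. For a set $T$ of \emph{sources} let $F_T(U)=d(U)-\lambda|T\cap U|$.
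\end{definition}

\begin{lemma}\label{lem:uncross}
Let $P$ be closed for $F_T$ in a $\lambda$-connected domain $D$. Then $d(P)\le\lambda|T\cap P|$, and $P$ contains every tight subset of $D$ that meets $P$ or $T$.
\end{lemma}

In particular, a closed set for a single source $a$ is the largest tight subset of $D$ that contains $a$, or is empty if there is none. Closed sets can be maintained in almost-linear time.

\begin{lemma}\label{lem:closure}
Let $D$ be a domain with bound $B$ and let $F(U)=\gamma d(U)+x(U)$. Here $\gamma\ge1$ and the values $x(v)$ are integers of absolute value $m^{O(1)}$. The value $x(v)$ is given when $v$ enters $D$, and afterwards there are at most $N$ decreases of such values in total. A deterministic \emph{closure structure} maintains a growing set that is closed for $F$ in $D$ after every step, in total time $\Oh(B+N)$.

During the lowering of an edge with tail in $D$, the structure names an \emph{alarm} value below the current capacity of that edge. It has to be run only when the alarm value is reached, when $D$ or $x$ changes, and at the start and end of such a lowering.
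\end{lemma}

A closed set has a small cut, but it may still be almost all of $D$. We therefore look for a few sinks that hit every set whose volume is large compared with its cut. The next lemma shows that they exist. Each sink in it absorbs an amount proportional to $\lambda$, and this is what makes our running time independent of $k$. Its proof is a counting argument reminiscent of Mader's work on highly connected pairs in graphs of large out-degree~\cite{Mad}.

\begin{lemma}\label{lem:exist}
Suppose $d(U)\ge\lambda$ for all nonempty $U\subseteq D$. For every function $s\ge0$ on $D$ there is a set $R$ of at most $s(D)/\lambda$ tokens such that $s(U)\le2d(U)+2\lambda R(U)$ for all $U\subseteq D$.
\end{lemma}

Sinks chosen for the final network would work at all earlier times. We do not know the final network in advance, but we can compete with this choice.

\begin{lemma}\label{lem:sinks}
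Let $D$ be a $\lambda$-connected domain with integer bound $B$, let $w$ be a growing set of at most $2B$ tokens on $D$, and let $j\ge0$ be an integer with $L^j\le B$. There is a randomized algorithm that maintains a growing token set $R$ with the following guarantee. For every fixed evolution of the network, $D$ and $w$, with probability at least $1-m^{-5}$, it takes total time $\Oh(B)$ and after every step
\begin{equation}\label{eq:sinks}
R(D)\le\frac{\chi B}{L^j}\qquad\text{and}\qquad
\frac{w(U)}{L^j}\le\beta\,\frac{d(U)}{\lambda}+R(U)\quad\text{for all }U\subseteq D.
\end{equation}
For $j=0$ it returns $R=w$. It observes the capacities only through closure structures.
\end{lemma}

\section{Tight sets in almost-linear time}\label{sec:tight}

Let $D$ be a fixed vertex set in which initially every nonempty subset has $d(U)\ge\lambda$. Let $Z$ be the union of its tight subsets. The operation $\Lower(e)$ applies to an edge with tail in $D\setminus Z$, at most once per edge. It lowers $e$ until its capacity is zero or its tail enters $Z$. Before each of these steps no tight set contains the tail, so $D$ stays $\lambda$-connected.

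\begin{theorem}\label{th:tight}
A Las Vegas data structure maintains $Z$ under $\Lower$. For every fixed sequence of operations its expected total time is $\Oh(\vol(D))$.
\end{theorem}

The structure is the following recursive procedure, started with $B=\vol(D)$. In recursive calls the domain grows over time. Each call reports the vertices of the tight subsets of its domain to its parent.

\paragraph*{Procedure $\Tight(D,B)$.}
Let $\ell\ge0$ be the smallest integer with $B/L^\ell<4\beta L^2$.
\begin{enumerate}
\item For $j=0,\dots,\ell$, maintain tokens $R_j$ by Lemma~\ref{lem:sinks} with $w=\vol$.
\item For each vertex $a$ with $R_\ell(a)>0$, maintain a closed set for $F_{\{a\}}$ in $D$ and report its vertices.
\item For $j=0,\dots,\ell-1$, run $\Split(j)$ and report all vertices reported by its recursive calls.
\end{enumerate}

In $\Split(j)$ the \emph{sources} are the vertices with a token of $R_j$, and the \emph{sinks} are those with a token of $R_{j+1}$. The procedure is responsible for the tight sets that contain a source and no sink. Put
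\[
q=B/L^{j+1},\qquad t=\lfloor q/(2\beta L)\rfloor .
\]
We have $q\ge4\beta L$ and hence $t\ge q/(4\beta L)$. As the sources appear, we fill groups $T_1,\dots,T_p$ of at most $t$ sources each, where $p=\lceil\chi Lq/t\rceil=\Oh(1)$.

If all sinks were known from the start, we could exclude them, and by~\eqref{eq:sinks} the closed set of each group would be small. A closure structure cannot give up a vertex, however, so a closed set may become large when sinks appear late. We pass such sets to a further \emph{layer}, which works with newer sinks. A layer starts over when it has passed on too much.

\paragraph*{Procedure $\Split(j)$.}
There are layers $i=0,\dots,\log L$. Layer $i$ receives a set $D_i$ with $\vol(D_i)\le B/2^i$, where $D_0=D$. Each layer works in \emph{runs}, and $D_i$ is growing within a run. A run of a layer $i<\log L$ starts with no group marked, and draws a uniformly random order of the groups. In each step we do the following for $i=0,\dots,\log L-1$.
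\begin{enumerate}
\item Let $E$ consist of the vertices of $D_i$ that were not sinks when the run first received them. For each group $g$, update a closed set $P_g$ for $F_{T_g}$ in $E$.
\item Let $X$ denote the union of the sets $P_g$ of the marked groups. While some unmarked group has $\vol(P_g\setminus X)>B/L$, mark it.
\item If $\vol(X)>B/2^{i+1}$, the layer \emph{overflows}. End the runs of all layers $i'\ge i$, start new ones, and return to item~1 for layer $i$.
\item Set $D_{i+1}=X$. A vertex $v\in\bigcup_gP_g\setminus X$ is \emph{owned} by the first group $g$ in the random order with $v\in P_g$.
\end{enumerate}
This defines one \emph{owned set} for each group. A run of the last layer has the single owned set $D_{\log L}$. Every owned set has volume at most $B/L$.

When an owned set $O$ first becomes nonempty, we start a call $\Tight(O,2\vol(O))$. Vertices that join $O$ later are added to the domain of this call, and vertices that leave $O$ stay in it. If an addition would exceed the bound of the call, we discard the call and start $\Tight(O,2\vol(O))$ for the current $O$. The calls of a run are discarded when the run ends.

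\medskip
Correctness rests on Lemma~\ref{lem:uncross}: the vertices of a tight subset of $E$ all lie in the same sets $P_g$, so they have the same owner. The running time rests on two facts. Every overflow is paid for by new sink tokens, and within a run a vertex changes its owner only $O(\log m)$ times in expectation.

\section{keSCCs in $m^{1+o(1)}$ time}\label{sec:algo}

The algorithm maintains a partition of the vertices such that every keSCC lies in one part. Initially there is a single part. For each new part $X$ with at least two vertices it starts a \emph{phase}.

Let $\size(v)$ be one plus the number of edges of $G[X]$ incident with $v$ at the start of the phase. Put
\[
W=\size(X),\qquad \lambda=Wk-1,\qquad J=\lceil\log(Wk)\rceil .
\]
For $0\le j<J$, the network $H_j^+$ has vertex set $X\cup\{r\}$, where $r$ is new, and the following edges:
\begin{itemize}
\item every edge of $G[X]$, with capacity $W$ times its weight;
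\item for every $v\in X$, a \emph{penalty edge} $(v,r)$ of capacity $2^j\size(v)$;
\item for every $v\in X$, a \emph{temporary edge} $(v,r)$ of capacity $Wk$.
\end{itemize}
The network $H_j^-$ is built in the same way from the reverse of $G[X]$.

The phase keeps a set $A\subseteq X$ of \emph{alive} vertices, which is its current part. An edge of one of the networks is \emph{obsolete} if it has positive capacity, its tail is alive, and one of the following holds: it is temporary, it has been deleted from $G$, or its head is in $X\setminus A$. An edge whose tail is no longer alive is thus never changed again.

\paragraph*{Procedure $\Phase(X)$.}
Set $A=X$. Choose a root $s\in X$ with probability $\size(s)/W$. Start the structure of Theorem~\ref{th:tight} on each of the $2J$ networks, with $D=X\setminus\{s\}$. Whenever there is an obsolete edge, do the following.
\begin{enumerate}
\item Choose an obsolete edge $e$ in a network $H_j^\pm$ with $j$ as large as possible, breaking ties by a fixed rule. Call $\Lower(e)$.
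\item Let $S=Z\cap A$, where $Z$ belongs to that network. If $S\ne\emptyset$, remove $S$ from $A$ and make it a new part.
\item If $\size(A)\le W/2$, end the phase and make $A$ a new part.
\end{enumerate}

The partition is output, and the next edge deletion is accepted, when no running phase has an obsolete edge.

\begin{theorem}[Correctness]\label{th:corr}
Whenever no running phase has an obsolete edge, the parts are the vertex sets of the keSCCs of $G$.
\end{theorem}

The two networks with $j=0$ would suffice for correctness. The others provide balance. If a cut is found in $H_j^+$ from a side that is at least twice as large as the other side, then the other side was already due to be split off in $H_{j+1}^-$. This argument fails if the other side contains the root, which is why the root is random.

\begin{lemma}\label{lem:balance}
Fix the sequence of edge deletions. With probability at least $1/6$ over the choice of $s$, every new part created by the phase has size at most $2W/3$.
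\end{lemma}

\begin{theorem}[Runtime]\label{th:time}
The expected total time of the algorithm is $\Oh(m)$.
\end{theorem}

Theorems~\ref{th:corr} and~\ref{th:time} together give Theorem~\ref{th:main}.

\section{Extension to all $k$ at once}\label{sec:all}

The \emph{strength} of an edge is the largest $k$ for which its ends lie in one keSCC, or $0$ if there is no such $k$. For each $k\ge1$, the keSCCs are the weakly connected components formed by the edges of strength at least $k$. The strengths therefore describe all of these partitions.

\begin{corollary}\label{cor:all}
Under the assumptions of Theorem~\ref{th:main}, the exact strengths of all edges can be computed in expected time $m^{1+o(1)}$.
\end{corollary}

\appendix

\section{Missing proofs}\label{sec:proofs}

\subsection{Closed sets and sinks}

\begin{proof}[Proof of Lemma~\ref{lem:uncross}]
The first claim restates $F_T(P)\le0$. Let $S\subseteq D$ be tight. If $S$ meets $P$, then $d(S\cap P)\ge\lambda=d(S)$, and submodularity gives $d(S\cup P)\le d(P)$. If $S$ avoids $P$ and meets $T$, then $d(S\cup P)\le d(P)+\lambda$, and $S\cup P$ contains more sources than $P$. In both cases $F_T(S\cup P)\le F_T(P)$. As $P$ is closed, $S\subseteq P$.
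\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exist}]
For $Y\subseteq D$ let $d^-(Y)$ be the capacity of the edges from $D\setminus Y$ to $Y$. Choose a maximal token set $R$ subject to
\begin{equation}\label{eq:absorb}
\lambda R(Y)\le d^-(Y)+s(Y)\qquad\text{for all }Y\subseteq D.
\end{equation}
The case $Y=D$ gives $R(D)\le s(D)/\lambda$. By~\eqref{eq:absorb} and the max-flow min-cut theorem, there is a flow within $D$ that respects the capacities, draws an amount $u(v)\in[0,s(v)]$ from each $v$, and delivers exactly $\lambda R(v)$ to each $v$.

In the residual network of this flow, let $\bar d(Y)$ be the capacity leaving $Y$, including the edges that leave $D$. Let $\bar d^-(Y)$ be the capacity entering $Y$ from $D\setminus Y$. With $\bar s=s-u\ge0$ we have
\begin{align}
\bar d(Y)&=d(Y)-u(Y)+\lambda R(Y),\label{eq:resout}\\
\bar d^-(Y)+\bar s(Y)&=d^-(Y)+s(Y)-\lambda R(Y).\notag
\end{align}
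By the maximality of $R$, every vertex of $D$ lies in a set $Y$ with $\bar d^-(Y)+\bar s(Y)<\lambda$.

Let $U\subseteq D$ be nonempty, and let $Y_1,\dots,Y_N$ be a minimal family of such sets that covers $U$. Let $U_i$ consist of the vertices of $U$ that are covered only by $Y_i$. The sets $U_i$ are nonempty and disjoint. A residual edge leaving $U_i$ either leaves $U$ or enters some $Y_{i'}$ with $i'\ne i$. Using $d(U_i)\ge\lambda$ and~\eqref{eq:resout}, we get
\[
N\lambda-u(U)\le\sum_i\bar d(U_i)\le\bar d(U)+\sum_i\bar d^-(Y_i)\le\bar d(U)+N\lambda-\bar s(U).
\]
Thus $\bar s(U)\le\bar d(U)+u(U)=d(U)+\lambda R(U)$. Since $\bar d(U)\ge0$, also $u(U)\le d(U)+\lambda R(U)$. The sum of these two inequalities is the claim.
\end{proof}

\subsection{The data structure for tight sets}

We prove Theorem~\ref{th:tight}, assuming Lemmas~\ref{lem:closure} and~\ref{lem:sinks}. We abort the structure if one of its token sets exceeds its stated size bound. Aborts are dealt with at the end of the proof.

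\subsubsection{Correctness}

\begin{lemma}\label{lem:tightcorr}
After every completed step, the vertices reported so far by a call $\Tight(D,B)$ are exactly those in tight subsets of $D$. This holds for all outcomes of the random choices.
\end{lemma}

\begin{proof}
We use induction on $B$, noting that recursive calls have bound at most $2B/L$. Every reported vertex lies in a tight set, by Lemma~\ref{lem:uncross} or by induction, because tight sets stay tight.

Conversely, let $S\subseteq D$ be tight. Since $R_0=\vol$, there is a largest $j\le\ell$ with $R_j(S)>0$. If $j=\ell$, then $S$ is reported in item~2 of $\Tight$.

Otherwise $S$ contains a source of $\Split(j)$, and none of its vertices has ever been a sink of $\Split(j)$. Let $i$ be the last layer with $S\subseteq D_i$. If $i=\log L$, then $S$ lies in the owned set of that layer. If $i<\log L$, then $S\subseteq E$. By Lemma~\ref{lem:uncross}, some $P_g$ contains $S$, and every $P_g$ that meets $S$ contains it. Hence $S$ avoids $X$, for otherwise $S\subseteq X=D_{i+1}$. So all vertices of $S$ have the same owner.

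In both cases $S$ lies in the domain of a recursive call, which reports it.
\end{proof}

\subsubsection{Runtime}

Say that a call is \emph{good} if the guarantee of Lemma~\ref{lem:sinks} holds for all of $R_0,\dots,R_\ell$.

\begin{lemma}\label{lem:runs}
In a good call, layer $i$ of $\Split(j)$ has at most $2^{i+3}\chi$ runs.
\end{lemma}

\begin{proof}
Consider an overflow of layer $i$ at which $N$ groups are marked. Each marking added more than $B/L$ to $\vol(X)$, so $\vol(X)\ge NB/L$. Each $P_g$ has $d(P_g)\le\lambda t$, so $d(X)\le N\lambda t$. Now~\eqref{eq:sinks} gives
\[
\vol(X)\le\frac Bq\bigl(\beta Nt+R_{j+1}(X)\bigr)
\le\frac{NB}{2L}+\frac BqR_{j+1}(X)
\le\frac{\vol(X)}2+\frac BqR_{j+1}(X).
\]
Since $\vol(X)>B/2^{i+1}$, it follows that $R_{j+1}(X)>q/2^{i+2}$.

No vertex of $X$ was a sink when the run received it. All of these tokens were therefore created during the run. There are at most $\chi q$ tokens in total, so layer $i$ overflows at most $2^{i+2}\chi$ times. Apart from the first one, every run of layer $i$ is started by an overflow of a layer $i'\le i$. Summing over $i'$ gives the claim.
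\end{proof}

\begin{lemma}\label{lem:children}
In a good call with bound $B$, the bounds of the direct recursive calls sum to $O(\chi B\log^3m)$ in expectation over the random orders.
\end{lemma}

\begin{proof}
Fix a run and a vertex $v$. The sets $P_g$ and $X$, and the duration of the run, do not depend on the random orders. The $z$-th group whose closed set gains $v$ can become the owner of $v$ only if it precedes the $z-1$ earlier ones in the random order. This has probability $1/z$. Hence $v$ joins $O(\log m)$ owned sets in expectation.

Next consider one owned set $O$. Suppose that a call with bound $b$ is replaced after $O$ has gained vertices of volume $a$ since the start of that call. Then $a>b/2$, and the new bound is at most $2(b/2+a)\le4a$. So the bounds of all calls for $O$ sum to at most four times the volume that ever joins $O$.

By Lemma~\ref{lem:runs}, the runs of one layer receive total volume at most $8\chi B$. There are $O(\log^2m)$ pairs $(j,i)$.
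\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tight}]
Every vertex keeps a list of the closure structures whose domain contains it. During $\Lower(e)$ we keep the alarm values for $e$ in a heap. We jump directly to the step at which the largest of them, or zero, is reached. In the skipped steps no closed set changes, and hence no other maintained set changes. In a step that is not skipped, we run only the components whose alarm is reached or whose input changes. Each component runs after those that produce its input. The cost of this scheduling is dominated, up to a factor $\Oh(1)$, by the cost of the components themselves.

Consider a good call with bound $B$, without its recursive calls. Item~1 of $\Tight$ takes time $\Oh(B)$. Item~2 uses fewer than $4\chi\beta L^2$ closure structures with bound $B$. A run of layer $i$ uses $p$ closure structures with bound $B/2^i$, each with at most $t\le B/L$ decreases of $x$. Updating the counters $\vol(P_g\setminus X)$ and the owners takes time $\Oh(1)$ per vertex and run. By Lemma~\ref{lem:runs} the call takes time $\Oh(B)$.

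The input of a call is determined by the fixed sequence of operations and the random choices of its ancestors. Given this input, the call fails to be good with probability at most $(h+1)m^{-5}$. Consider the calls all of whose proper ancestors are good. The recursion has depth at most $2h$, because $(L/2)^{2h}\ge10m$. By Lemma~\ref{lem:children} and~\eqref{eq:param}, the expected sum of the bounds of these calls is $\Oh(\vol(D))$. This also bounds their expected number. A union bound and Markov's inequality show that, with probability at least $1/2$, all calls are good and the total time is within a fixed budget $\Oh(\vol(D))$.

If the budget is exceeded or the structure aborts, we start again with fresh random choices and replay the operations so far. By Lemma~\ref{lem:tightcorr}, their outcomes do not depend on the random choices. The expected number of attempts is therefore at most two.
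\end{proof}

\subsection{The algorithm for keSCCs}

\subsubsection{Correctness}

\begin{proof}[Proof of Theorem~\ref{th:corr}]
At the start of a phase the temporary edges ensure that every nonempty subset of $X$ has $d>\lambda$. Item~2 of $\Phase$ maintains that no tight set of any network contains an alive vertex. All calls of $\Lower$ are thus permitted.

Suppose that item~2 finds $S\ne\emptyset$, say in $H_j^+$. Every tight set that meets $A$ became tight in the last step, so it contains the tail of $e$. By submodularity, the union of two intersecting tight sets is tight. Hence $S=U\cap A$ for a single tight set $U$, and $s\notin U$. Undeleted edges between alive vertices have their full capacity, so
\[
W\omega(S,A\setminus S)\le d(U)<Wk .
\]
Therefore no keSCC is divided. The case of $H_j^-$ is symmetric. Deleting an edge can only refine the keSCCs, so every keSCC always lies in one part.

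Now suppose that a phase has no obsolete edge, and let $\emptyset\ne U\subseteq A\setminus\{s\}$. In $H_0^+$ we have
\[
W\omega(U,A\setminus U)+\size(U)=d(U)\ge Wk .
\]
As $\size(U)<W$, this gives $\omega(U,A\setminus U)\ge k$. In the same way $H_0^-$ gives $\omega(A\setminus U,U)\ge k$. So every part induces a $k$-edge-connected graph.
\end{proof}

\subsubsection{Runtime}

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
We compare the phase with an \emph{ideal phase}, which has no root. Call $U\subseteq X$ \emph{proper} if $A\not\subseteq U$. The ideal phase maintains the following invariant in each of its networks:
\begin{center}
every nonempty proper set $U$ has $d(U)\ge\lambda$, and $d(U)>\lambda$ if $U$ meets $A$.
\end{center}
This holds initially, and removing vertices from $A$ cannot violate it.

The ideal phase selects and lowers obsolete edges by the rule of $\Phase$. The tail of a lowered edge is alive, so after each step all nonempty proper sets still have $d\ge\lambda$. Let $\mathcal U$ be the family of proper sets that meet $A$ and have $d=\lambda$ after the step. If $\mathcal U$ is not empty, the lowering stops. We then choose $U^*\in\mathcal U$ with $\size(U^*\cap A)$ as large as possible, and subject to this maximal under inclusion, breaking ties by a fixed rule. The ideal phase removes $U^*\cap A$ from $A$, and it ends if $\size(A)\le W/2$.

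We check that the invariant is restored unless the ideal phase ends. Let $U\in\mathcal U$, and let $A$ be the alive set before the removal. Both $U$ and $U^*$ contain the tail of the lowered edge. If $U\cup U^*$ is proper, then it belongs to $\mathcal U$ by submodularity, and the choice of $U^*$ gives $U\subseteq U^*$. So $U$ loses all its alive vertices. If $U\cup U^*$ is not proper, then $\size(U^*\cap A)\ge\size(A)/2$, and the ideal phase ends.

Next we bound a removed set. Let $S=U^*\cap A$ and $T=A\setminus U^*$, and suppose that $U^*$ was found in $H_j^+$. We claim that
\[
W\omega(S,T)+2^j\size(S)\le d(U^*)<Wk\le W\omega(S,T)+2^{j+1}\size(T).
\]
Only the last inequality needs an argument. If $j+1=J$, it follows from $2^J\ge Wk$ and $T\ne\emptyset$. Otherwise $H_{j+1}^-$ has no obsolete edge, so the right-hand side equals $d(T)$ in that network, and the invariant applies to $T$. It follows that $\size(S)<2\size(T)$. The case of $H_j^-$ is symmetric.

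Every removal thus takes less than two thirds of $\size(A)$, and $\size(A)>W/2$ before it. So all parts created by the ideal phase have size at most $2W/3$, and its final alive set $A^*$ has size at least $W/6$.

The set $A^*$ does not depend on $s$. Hence $s\in A^*$ with probability at least $1/6$. We show by induction on the steps that the real phase then coincides with the ideal one. The tight sets of the real phase that meet $A$ are exactly the members of $\mathcal U$ that avoid $s$. If $\mathcal U\ne\emptyset$, they include $U^*$. Their union belongs to $\mathcal U$, so it equals $U^*$. Both phases therefore remove the same set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:time}]
By Theorem~\ref{th:corr}, the output partition is determined by the deletions made so far. It reveals nothing about the random choices, so we may treat the deletion sequence as fixed. Given the starting state of a phase and its root, the operations on each network are determined. Each network has volume at most $3W+1\le10m$, and there are $2J=O(\log m)$ networks. By Theorem~\ref{th:tight}, the phase takes expected time $\Oh(W)$.

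Charge $\Oh(\size(v))$ of this time to each $v\in X$. Along the successive phases that contain $v$, the value $W$ never increases. By Lemma~\ref{lem:balance} it drops to at most $2W/3$ with probability at least $1/6$ each time. So $v$ takes part in $O(\log m)$ phases in expectation, and the total is $\Oh(m)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Suppose that all strengths lie in an integer interval $[a,b]$. Initially $a=0$ and $b$ is the total weight. If $a<b$, compute the keSCCs for $k=\lceil(a+b)/2\rceil$. The edges inside them keep their strengths in the disjoint union of the keSCCs, and we recurse on this graph with $[k,b]$. For the other edges we contract each keSCC and recurse with $[a,k-1]$.

Contraction preserves the strengths of these edges. Indeed, let $k'\le k$. The image of a $k'$-edge-connected subgraph is $k'$-edge-connected. So is the preimage of a $k'$-edge-connected subgraph of the contracted graph, since each of its cuts either divides a keSCC or is a cut of that subgraph.

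We discard isolated vertices in every call. Each edge occurs in one call at each of the $O(\log m)$ recursion depths, so the total time is $\Oh(m)$.
\end{proof}

\section{Selecting the sinks online}\label{sec:sinks}

We prove Lemma~\ref{lem:sinks} by induction on $j$. Given sinks for $j$, we divide them into $L$ random groups and find a small fractional set of sinks that serves each group. This fractional set may be spread too thinly to be sampled directly. A second use of the induction hypothesis concentrates it, after which sampling works.

\subsection{Fractional sinks}

Let $\kappa=\lceil1+4\log(40m)\rceil$.

\begin{lemma}\label{lem:spread}
Let $D$ be a domain with integer bound $B$, and let $\tau\le B$ and $\sigma\le m^{O(1)}$ be positive integers. Let $T_1,\dots,T_L$ be growing sets of at most $\tau$ tokens each. Suppose that there is a fixed function $\mu^*\ge0$ with sum at most $\tau$, unknown to the algorithm, such that after every step
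\[
T_g(U)\le\sigma d(U)/\lambda+\mu^*(U)\qquad\text{for all $g$ and all }U\subseteq D .
\]
Then in deterministic total time $\Oh(B)$ we can maintain a growing set $\mu$ of at most $\kappa B$ tokens such that after every step
\[
T_g(U)\le2\sigma d(U)/\lambda+(\tau/B)\mu(U)\qquad\text{for all $g$ and all }U\subseteq D .
\]
\end{lemma}

\begin{proof}
Put $\eta=\tau/B$. A vertex enters with $\mu(v)=\vol(v)$. For each $g$ we use layers $i=0,\dots,\lfloor\log\tau\rfloor$, which work in runs and are updated in increasing order. Layer $0$ has domain $D_0=D$. A run of layer $i$ records the value $\nu(v)=\mu(v)$ when it first receives $v$. It maintains a closed set $P$ in $D_i$ for
\[
F_i(U)=2\sigma d(U)/\lambda+\eta\nu(U)-T_g(U).
\]
Lemma~\ref{lem:closure} applies after multiplication by $\lambda B$.

If $T_g(P)\le\tau/2^{i+1}$, we set $D_{i+1}=P$. As $F_i(P)\le0$, we then have $\vol(D_{i+1})\le\nu(P)\le B/2^{i+1}$.

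Otherwise the layer \emph{overflows}. If in addition $\eta\mu(P)\le2T_g(P)$, we double $\mu$ on $P$. In either case we start new runs of all layers $i'\ge i$ of this group.

\emph{The number of tokens.}
At a doubling, $F_i(P)\le0$ gives $\sigma d(P)/\lambda\le T_g(P)/2$. The hypothesis then gives $T_g(P)\le2\mu^*(P)$. A value $\mu(v)$ is doubled only while it is at most $2B$, hence at most $\log(4B)$ times. Summing over the doublings of all groups, we obtain
\[
\sum T_g(P)\le2\tau\log(4B).
\]
So the doublings increase $\eta\mu(D)$ by at most $4\tau\log(4B)$ in total, and $\mu(D)\le\kappa B$.

\emph{Time.}
Fix $g$ and $i$. By the last display, at most $2^{i+2}\log(4B)$ overflows of this layer cause a doubling. At any other overflow,
\[
\eta\mu(P)-\eta\nu(P)>2T_g(P)-T_g(P)>\tau/2^{i+1}.
\]
Doublings have added at least this much to $\eta\mu(D)$ during the run. This can happen in at most $2^{i+3}\log(4B)$ runs. Hence layer $i$ has $O(2^i\log m)$ runs, including those started by earlier layers. Each run sees volume at most $B/2^i$ and at most $\tau/2^i$ tokens, so it takes time $\Oh(B/2^i)$.

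\emph{The inequality.}
Fix $g$, and define $F$ like $F_i$ but with the current $\mu$ in place of $\nu$. Let $U\subseteq D_i$, and let $P=D_{i+1}$ be the closed set of layer $i$. Then $F_i(U\cup P)\ge F_i(P)$, so submodularity gives $F_i(U)\ge F_i(U\cap P)$. Since $\mu\ge\nu$, also $F(U)\ge F(U\cap P)$. The closed set of the last layer contains no token of $T_g$, so it is empty. Chaining these inequalities gives $F(U)\ge F(\emptyset)=0$ for every $U\subseteq D$.
\end{proof}

\subsection{Rounding}

Below, $C$ is a sufficiently large constant.

\begin{lemma}\label{lem:sample}
Let $\rho>0$ with $\pi=16C\rho\log m\le1$. Let $T$ and $Q$ be fixed token sets with $T(U)\le\gamma d(U)+\rho Q(U)$ for all $U\subseteq D$. Let $R$ contain each token of $Q$ independently with probability $\pi$. Then, with probability at least $1-T(D)m^{-C}$, we have $T(U)\le(\gamma/\rho)d(U)+R(U)$ for all $U\subseteq D$.
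\end{lemma}

\begin{proof}
By Observation~\ref{obs:route} there are paths such that weight $1$ starts at each token of $T$ and weight at most $\rho$ ends at each token of $Q$. Keep the paths that end outside $D$ or at a token of $R$.

Consider a token of $T$. If half of its weight ends outside $D$, it keeps at least $1/2\ge\rho$. Otherwise the kept weight that ends in $D$ is a sum of independent variables in $[0,\rho]$ with mean at least $\pi/2$. By Chernoff's bound it is at least $\pi/4\ge\rho$, except with probability $m^{-C}$.

Suppose that every token keeps weight at least $\rho$. A kept path that starts in $U$ either leaves $U$ or ends at a token of $R$ in $U$. Hence $\rho T(U)\le\gamma d(U)+\rho R(U)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sinks}]
We prove~\eqref{eq:sinks} with $\chi_j$ and $\beta_j$ in place of $\chi$ and $\beta$, where
\[
\chi_0=2,\qquad\chi_{j+1}=\chi_j^2\log^4m,\qquad\beta_0=0,\qquad\beta_{j+1}=2\beta_j+4L^2 .
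\]
Since $j\le h$, we have $\chi_j\le\chi$ and $\beta_j\le\beta$. For $j=0$ take $R=w$.

Suppose that the algorithm for $j$ is given and that $L^{j+1}\le B$. Put
\[
\tau=\Bigl\lceil\frac{C\chi_jB\log m}{L^{j+1}}\Bigr\rceil,\qquad
\rho=\frac{\kappa\tau L^j}{B},\qquad\pi=16C\rho\log m .
\]
Then $1/L\le\rho=O(\chi_j\log^2m/L)$. By~\eqref{eq:param}, $\tau\le B$ and $\pi\le1$. The algorithm for $j+1$ has four stages. Each uses fresh random choices and receives no feedback from later stages.
\begin{enumerate}
\item Run the algorithm for $j$ on $w$ and obtain $Q$. Put each token of $Q$, when it appears, into a uniformly random one of the groups $T_1,\dots,T_L$.
\item Apply Lemma~\ref{lem:spread} to these groups with $\sigma=2L$, and obtain $\mu$.
\item Run the algorithm for $j$ on $w'(v)=\lceil\mu(v)/\kappa\rceil$ and obtain $Q'$. Note that $w'(D)\le2B$.
\item Put each token of $Q'$, when it appears, into $R$ with probability $\pi$.
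\end{enumerate}

We first verify the hypothesis of Lemma~\ref{lem:spread}. Consider the final state of the network, of $D$ and of $Q$. Lemma~\ref{lem:exist} with $s=\lambda Q/L$ gives a set $R^*$ of at most $Q(D)/L\le\chi_jB/L^{j+1}$ tokens with
\[
Q(U)\le2L\,d(U)/\lambda+2L\,R^*(U)\qquad\text{for all }U\subseteq D.
\]
Fix paths as in Observation~\ref{obs:route}, with weight $1$ starting at each token of $Q$ and weight at most $2L$ ending at each token of $R^*$. These paths do not depend on the grouping.

The weight that one group sends to one token of $R^*$ is a sum of independent variables in $[0,1]$ with mean at most $2$. By Chernoff's bound, with high probability all of these sums are at most $C\log m$, and all groups have at most $\tau$ tokens. Then $\mu^*=C\log m\cdot R^*$ satisfies the hypothesis in the final state. It also does so at all earlier times, since $D$ and the groups only grow and the capacities only decrease.

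Stages~2 and~3 now give, after every step and for all $g$ and $U\subseteq D$,
\[
T_g(U)\le4L\frac{d(U)}\lambda+\frac{\kappa\tau}{B}w'(U)
\le(4L+\rho\beta_j)\frac{d(U)}\lambda+\rho Q'(U).
\]
We apply Lemma~\ref{lem:sample} to each group and each of the $m^{O(1)}$ steps. Using $1/\rho\le L$, we get with high probability
\[
T_g(U)\le(4L^2+\beta_j)\frac{d(U)}\lambda+R(U).
\]
The average of the left-hand side over $g$ is $Q(U)/L$. With the guarantee of stage~1 this yields
\[
\frac{w(U)}{L^{j+1}}\le\frac{\beta_j}L\cdot\frac{d(U)}\lambda+\frac{Q(U)}L
\le\beta_{j+1}\frac{d(U)}\lambda+R(U).
\]
The expected size of $R$ is at most $\pi\chi_jB/L^j$, and this quantity is at least $C\log m$. So with high probability $R(D)\le2\pi\chi_jB/L^j\le\chi_{j+1}B/L^{j+1}$.

For large $C$, the events introduced in this induction step fail with total probability at most $m^{-6}$. The recursion contains fewer than $2^h$ such steps, and each takes time $\Oh(B)$.
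\end{proof}

\section{Maintaining a closed set}\label{sec:closure}

We prove Lemma~\ref{lem:closure} with the following result of van den Brand et al.~\cite[Definition~5.2 and Theorem~5.4]{BCK}. We write $\partial U$ for the set of edges with exactly one end in $U$.

\begin{theorem}[Min-ratio cuts]\label{th:ratio}
Consider a connected undirected multigraph of size at most $M$ with positive edge weights $\tilde w$, a vertex vector $\phi$ with sum zero, vertex potentials $y$, and a threshold $\xi>0$. Suppose that the weights, their inverses and the entries of $\phi$ are bounded in absolute value by $2^{\log^{O(1)}M}$. For some $\alpha=2^{O(\log^{5/6}M\log\log M)}$, a deterministic data structure with initialization time $\alpha M$ supports the following in amortized time $\alpha$ per operation or reported edge.
\begin{enumerate}
\item Insert or delete an edge, move an amount of $\phi$ from one vertex to another, or query a potential.
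\item After an update, return $\phi(S)\le0$ and a number $\Omega\ge\tilde w(\partial S)$ for an implicit set $S$ such that $\phi(S)/\Omega\le\alpha^{-1}\phi(U)/\tilde w(\partial U)$ for every nonempty proper vertex set $U$.
\item \emph{Toggle} this set, that is, add a given amount of at most $1/\Omega$ to the potentials in $S$. The structure then reports a set of edges. This set includes every edge $e=uv$ for which $\tilde w_e(y_u-y_v)$ has changed by at least $\xi$ since $e$ was inserted or last reported.
\end{enumerate}
During $T$ toggles at most $\alpha T/\xi$ edges are reported.
\end{theorem}

We pad each graph to at least $2^{\sqrt{\log m}}$ vertices, so that numbers of size $m^{O(1)}$ are admissible. Both the padding and $\alpha$ cost a factor $\Oh(1)$. We set $\xi=1/(128\alpha)$.

\paragraph*{The flow problem.}
Let $P$ be the maintained set, initially empty. The structure \emph{holds} a value for each $x(v)$ and each capacity, which is never below the true value. When $v$ enters $P$, the held values of $x(v)$ and of the edges leaving $v$ are frozen. Let $\bar F$ be $F$ computed from the held values, and put
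\[
g(U)=\bar F(P\cup U)-\bar F(P)\qquad\text{for }U\subseteq D\setminus P .
\]
The function $g$ is submodular and integer-valued. We maintain the invariant $g\ge0$, and we add a set $U$ to $P$ only if $g(U)=0$.

Let $K_0=m^{O(1)}$ be an integer that bounds every $|x(v)|$ and also $\gamma$ times the total capacity. Put $Y=m^2$ and $K=2YK_0$. We build a graph on $(D\setminus P)\cup\{o\}$, where $o$ stands for all vertices outside $D$, and we call its edges \emph{arcs}.
\begin{itemize}
\item Every edge with tail in $D\setminus P$ and head outside $P$ gives an arc with $\gamma$ times its held capacity. Arcs of capacity zero are omitted.
\item Every $v\in D\setminus P$ has a \emph{special arc} $(v,o)$ whose capacity is $K$ plus the held value of $x(v)$.
\item Every $v\in D\setminus P$ has a supply $b_v$, equal to $K$ plus $\gamma$ times the held capacity from $P$ to $v$.
\end{itemize}
The capacity $u_a$ of an arc $a$ will always be a positive integer. The value $g(U)$ equals the capacity of the arcs leaving $U$ minus $b(U)$.

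\paragraph*{The barrier.}
We keep real potentials $y_v$ with $y_o=0$. For an arc $a=(v,v')$ let $z_a=y_v-y_{v'}$. Define
\[
\Lambda(y)=\sum_au_a\max\{z_a,0\}-\sum_vb_vy_v,\qquad
\Phi(y)=\Lambda(y)-\sum_a\ln(2+u_a|z_a|).
\]
Arc $a$ contributes $\psi(u_az_a)$ to $\Phi$, where $\psi(t)=\max\{t,0\}-\ln(2+|t|)$. The function $\psi$ is convex and continuously differentiable, with $\psi'(0)=1/2$ and $\psi'(2)=3/4$. Put
\[
f_a=u_a\psi'(u_az_a),\qquad w_a=\min\{f_a,u_a-f_a\}=\frac1{|z_a|+2/u_a}.
\]
As functions of $z_a$, the quantity $1/w_a$ is $1$-Lipschitz and $f_a$ has derivative $w_a^2$.

Let $y^-_v=\min\{y_v,0\}$ and $U_\theta=\{v:y_v>\theta\}$. Decomposing the positive part of $y$ into level sets gives
\begin{equation}\label{eq:levels}
\Lambda(y)=\int_0^\infty g(U_\theta)\,d\theta+\Lambda(y^-),\qquad
\Lambda(y^-)\ge K\sum_v|y_v^-| .
\end{equation}

\paragraph*{Balancing.}
To \emph{refresh} an arc, we store the current values $\tilde z_a,\tilde f_a,\tilde w_a$ and insert the arc anew, with weight $\tilde w_a$, into the structure of Theorem~\ref{th:ratio}. The entry $\phi(v)$ is the net outflow of $\tilde f$ at $v$ minus $b_v$, and $\phi(o)$ makes the sum zero. We allocate $B$ vertices in advance. Each vertex that is not in use has $\phi=0$ and is joined to $o$ by a dummy edge of weight $1$. Potentials are read relative to $o$, with an offset so that a new vertex starts at $0$.

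While $\phi(S)/\Omega<-16\xi$, we toggle $S$ by $\xi/\Omega$ and refresh the reported arcs. Whenever the refresh of a special arc finds $y_v>Y$, we prune at $v$. When this loop stops, the state is \emph{balanced}.

\paragraph*{Pruning.}
To \emph{prune at $v$}, start with $U=\{v\}$. While $g(U)\ne0$, add to $U$ the vertex of largest potential among the vertices of $D\setminus(P\cup U)$ that are joined to $U$ by an arc in either direction. Then move $U$ into $P$, and update the arcs and supplies. With a heap, this takes time $\Oh(1)$ per arc incident with $U$. All of these arcs are removed.

\paragraph*{Updates.}
In a balanced state, define the \emph{safe amount} of an arc $a$ as
\[
\delta_a=\max\{1,\lfloor(u_a-f_a)/2\rfloor\}.
\]
To decrease $u_a$ to a target value, we repeatedly subtract $\delta_a$, refresh the arc, and balance. We call these subtractions \emph{full}. The last subtraction may be smaller, so that the target is met exactly. A decrease of $x(v)$ is a decrease of the special arc of $v$.

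A new vertex $v$ is inserted with $y_v=0$ and with held value $K_0$ for $x(v)$. The arcs that represent edges into $v$ are redirected from $o$ to $v$; we find them with a dictionary indexed by heads. We then balance, and decrease $x(v)$ to its true value.

Suppose that an edge $e$ with arc $a$ is being lowered. Its alarm is the largest value of $c(e)$ with $\gamma c(e)\le u_a-\delta_a$. An edge without an arc needs no alarm. Whenever the structure is run, it brings all its arcs up to date and then recomputes the alarm.

\subsection{Correctness}

Between toggles we have $\tilde w_a|z_a-\tilde z_a|\le\xi$ for every arc. A toggle changes the values $z_a$ by amounts $\Delta_a$ with $\sum_a\tilde w_a|\Delta_a|\le\xi$. So $\tilde w_a|z_a-\tilde z_a|\le2\xi$ also holds along a toggle. By the properties of $w_a$ and $f_a$ noted above, we always have
\begin{equation}\label{eq:stale}
w_a/2\le\tilde w_a\le2w_a,\qquad|f_a-\tilde f_a|\le8\xi\tilde w_a .
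\end{equation}
These bounds leave enough slack to round the stored values and the toggle amounts to $O(\log m)$ bits.

\begin{lemma}\label{lem:safe}
In a balanced state, $g(U)\ge1$ for every nonempty $U\subseteq D\setminus P$, and $g(U)\ge\delta_a$ for every arc $a$ leaving $U$.
\end{lemma}

\begin{proof}
The stopping rule gives $\phi(U)\ge-16\alpha\xi\,\tilde w(\partial U)=-\tilde w(\partial U)/8$. Let $\Sigma$ be the sum of $u_a-f_a$ over the arcs leaving $U$ and of $f_a$ over the arcs entering $U$. Then $\Sigma\ge w(\partial U)>0$. The net outflow of $f$ from $U$ minus $b(U)$ equals $g(U)-\Sigma$. By~\eqref{eq:stale},
\[
g(U)-\Sigma\ge-(1/8+8\xi)\,\tilde w(\partial U)\ge-w(\partial U)/2\ge-\Sigma/2 .
\]
Thus $g(U)\ge\Sigma/2>0$. Both claims follow, since $g(U)$ is an integer.
\end{proof}

All operations preserve the invariant $g\ge0$. For a subtraction this follows from Lemma~\ref{lem:safe}. After an insertion of $v$, the sets that avoid $v$ keep their values, and the held value $K_0$ ensures $g(U\cup\{v\})\ge g(U)$. After pruning $U$, the new function is $U'\mapsto g(U\cup U')$.

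\begin{lemma}\label{lem:prune}
Suppose that $\Lambda(y)<Y<y_v$. Then pruning at $v$ finds a set $U$ with $g(U)=0$, and it does not increase $\Lambda$.
\end{lemma}

\begin{proof}
By~\eqref{eq:levels} and integrality, there is a $\theta\in(0,y_v)$ with $g(U_\theta)=0$. The function $g$ is nonnegative, and it is additive over the weakly connected components of the graph induced by $U_\theta$. So the component of $v$ has value zero. The search adds all of this component before any other vertex. It therefore stops with a set $U\subseteq U_\theta$.

After pruning, the integrand in~\eqref{eq:levels} at any level $\theta'$ is $g(U\cup U_{\theta'})$. By submodularity this is at most $g(U_{\theta'})+g(U)-g(U\cap U_{\theta'})\le g(U_{\theta'})$.

The term $\Lambda(y^-)$ is unchanged, because $y^-$ vanishes on $U$. An arc into $U$ contributes nothing to it. An arc from $U$ to $v'$ contributes $u_a|y^-_{v'}|$, and so does the supply that replaces it.
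\end{proof}

We show in the next subsection that $\Lambda(y)<Y$ always holds and that balancing terminates. Given this, $P$ is closed after every step, as follows.

First, $\bar F(P)$ depends only on frozen values and is not changed by pruning. So $F(P)\le\bar F(P)=0$.

Second, let $U\subseteq D\setminus P$ be nonempty. Replacing a frozen value by the true one lowers the value of $P$ at least as much as the value of $P\cup U$. Apart from frozen values, only the arc $a$ of the edge being lowered can be out of date. Until its alarm is reached, it is out of date by less than $\delta_a$. Lemma~\ref{lem:safe} therefore gives $F(P\cup U)>F(P)$.

\subsection{Runtime}

By~\eqref{eq:stale}, a toggle changes $\Phi$ by at most
\[
\frac\xi\Omega\,\phi(S)+8\xi\sum_a\tilde w_a|\Delta_a|\le-16\xi^2+8\xi^2=-8\xi^2 .
\]

We prove by induction over the operations that $\Lambda(y)<Y$, that $|y_v|\le2Y$ for all $v$, and that the increases of $\Phi$ total $O(B\log m)$.

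While $\Lambda(y)<Y$, equation~\eqref{eq:levels} gives $y_v\ge-1/K_0$. Every remaining vertex had $y_v\le Y$ at the last refresh of its special arc. Since then, and up to the end of the next toggle, $y_v$ moves by at most $2\xi(Y+2)$. Hence $|y_v|\le2Y$, and every logarithmic term of $\Phi$ is $O(\log m)$.

At most $B$ arcs are ever created, and $\Phi$ can increase only in three ways.
\begin{itemize}
\item An insertion of $v$ does not change the terms of the redirected arcs. The new arcs leaving $v$ add at most $K_0\cdot(1/K_0)=1$.
\item Decreasing a capacity from $u$ to $u'\ge1$ adds at most $\ln(u/u')$, and decreasing it to zero adds $O(\log m)$. This totals $O(\log m)$ per arc.
\item By Lemma~\ref{lem:prune}, pruning adds $O(\log m)$ per removed arc.
\end{itemize}
Initially $\Phi=0$. So $\Lambda(y)\le\Phi(y)+O(B\log m)=O(B\log m)<Y$, which completes the induction. In particular all numbers passed to Theorem~\ref{th:ratio} are polynomially bounded, and so are the inverse weights.

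By~\eqref{eq:levels} we have $\Lambda\ge0$, so $\Phi\ge-O(B\log m)$. The decreases of $\Phi$ therefore also total $O(B\log m)$. It follows that there are $\Oh(B)$ toggles and $\Oh(B)$ reported arcs.

It remains to count the subtractions. A full subtraction has $\delta_a\ge(u_a-f_a)/4$.
\begin{itemize}
\item If $u_az_a\le2$, then $f_a\le3u_a/4$, so $\delta_a\ge u_a/16$. This happens $O(\log m)$ times per arc.
\item If $u_az_a>2$, then $u_a-f_a=w_a>1/(2z_a)$. Since $\psi'\ge1/2$ on the positive axis, the subtraction decreases $\Phi$ by at least $\delta_az_a/2\ge1/16$, unless it removes the arc. This happens $O(B\log m)$ times in total.
\end{itemize}
Every alarm causes a full subtraction. So there are $O(B\log m+N)$ alarms and other updates, and each of them causes $O(1)$ subtractions that are not full. The total time is $\Oh(B+N)$, which proves Lemma~\ref{lem:closure}.\qed

\section{Remark on vertex connectivity}\label{sec:vertex}

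Suppose that the maximal $k$-vertex-connected subgraphs with more than $k$ vertices could be computed in time $m^{1+o(1)}$ for every $k$. Then triangles could be detected in time $n^{2+o(1)}$. The reduction uses undirected edges, each of which stands for two opposite directed edges.

Take a tripartite graph with parts $V_1,V_2,V_3$ of size $n$, and let $k=2n+1$. Let $V_0$ be a set of $2n$ new vertices. On $V_0\cup V_2\cup V_3$, join all pairs except the input edges between $V_2$ and $V_3$. For $a\in V_1$, let $N_a$ be its input neighborhood, padded with vertices of $V_0$ to size $k-1$. Add $a$ and a twin $a'$, and join both to each other and to all of $N_a$. The new graph has $O(n^2)$ edges.

Consider a $k$-vertex-connected subgraph that has more than $k$ vertices and contains $a$. Its minimum degree is at least $k$, so it contains $a'$ and all of $N_a$. It contains no further vertex, because $N_a$ would separate such a vertex from $a$. It is thus a complete graph on $k+1$ vertices. So such a subgraph exists if and only if $N_a$ is a clique, that is, if and only if $a$ lies in no triangle of the input.

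\end{document}
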